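# Convex bodies with halving sections of constant area

Claude

*Autonomous unpublished manuscript*

*Abstract*

*Croft, Falconer and Guy asked whether a convex body must be a ball if the planes that cut off a fixed volume from it all have sections of equal area. We show that the answer is no in every dimension d ≥ 3. For bodies of revolution and planes that halve the volume, the two conditions become integral equations of Abel type. A derivative of order d/2 turns them into a single equation in a Banach algebra of power series, where the implicit function theorem applies. This gives an infinite-dimensional family of non-spherical solutions with real-analytic boundary and positive curvature. In four dimensions the family contains algebraic bodies. In contrast, a body of revolution with a continuous family of sections of constant area and constant moments of inertia is a ball.*

## 1. Introduction

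There are non-circular convex plane figures in which all chords that halve the area have the same length (Zindler, 1921). Auerbach (1938) showed that a log with such a cross section and density ½ floats in every position. In space, the size of a section and its moments of inertia are independent quantities, so this planar phenomenon leads to several different questions. Croft, Falconer and Guy (1991, pp. 19–20) collected them in one problem. Suppose that a convex body is cut by a family of planes, one for each direction, and consider the following conditions:

- (V) the planes cut off a constant volume;
- (A) the sections have constant area;
- (I) all principal moments of inertia of the sections equal one constant;
- (H) the planes are at a constant distance from a fixed point.

Must the body be a ball if two of these conditions hold? The question makes sense for hyperplanes in $\mathbb R^d$, where "area" means $(d-1)$-dimensional volume. This paper settles the pair (V), (A), using sections of the following kind.

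*Definition 1: a halving hyperplane of a convex body divides it into two parts of equal volume. Its intersection with the body is a halving section.*

There is exactly one halving hyperplane orthogonal to each direction. If the body is centrally symmetric and its halving sections have constant area, then it is a ball by the Funk–Minkowski theorem (Gardner, 2006, Section 7.2). Non-spherical examples must therefore be asymmetric.

The pair (V), (I) is Ulam's floating body problem. Várkonyi (2013) constructed non-spherical floating bodies of density ½ in $\mathbb R^3$, and Ryabogin (2022) obtained strictly convex ones in all dimensions $d\ge3$. The pair (A), (H) is a special case of a problem of Barker and Larman. For symmetric bodies of revolution in $\mathbb R^4$, Haddad and Ryabogin (2026) proved a positive result under an arithmetic condition on the area, while the preprint arXiv:2612.32525 gives a counterexample. Nazarov, Ryabogin and Zvavitch (2014) solved a related problem of Klee by constructing asymmetric bodies whose *maximal* sections have constant area. We know of no earlier answer for the pair (V), (A) in any dimension $d\ge3$.

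We prove that for every $d\ge 3$ there are non-spherical convex bodies whose halving sections all have the same area (Theorem 1). Following Auerbach (1938) and Várkonyi (2013), we prescribe the cutting planes and use them to parametrize the unknown generating curve. Like Várkonyi, we invert the resulting integral equations by a fractional derivative. Pairs of equations of this type also underlie the constructions of Nazarov et al. (2014) and Ryabogin (2022). The existence proofs in these three papers use perturbations that vanish on an interval. We instead estimate the fractional derivative on power series, which treats all dimensions at once and gives analytic boundaries.

The equations are derived in Sections 2.1–2.2 and transformed in Sections 2.3–2.4. Section 3 contains their solution, some examples, and a positive result for the pair (A), (I). The remaining cases are discussed in Section 4.

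## 2. Equations of the halving sections

### 2.1. Geometric criteria

Throughout, $d\ge3$, $m=(d-2)/2$, and $\kappa_k$ is the volume of the unit ball of $\mathbb R^k$. Points are written as $(x,y)\in\mathbb R^{d-1}\times\mathbb R$. We consider convex bodies $K$ invariant under all orthogonal maps of $x$.

Let $p$ be an even function, analytic near $[-1,1]$, with $p(0)=0$. For $0\le\sigma\le1$ put $\gamma=\sqrt{1-\sigma^2}$ and

$$H_\sigma=\{(x,y):\ \gamma\,(y-p(\sigma))=\sigma x_1\}. \tag{1}$$

Thus $\sigma$ is the sine of the inclination of $H_\sigma$, and $H_\sigma$ contains the point $(0,p(\sigma))$ of the axis. The rotated copies of the $H_\sigma$ about the axis include one hyperplane orthogonal to each direction.

Assume that the points $(0,p(\sigma))$ are interior to $K$. Let $A(\sigma)$ be the area of $K\cap H_\sigma$, and let $V(\sigma)$ be the volume of $K\cap\{\gamma(y-p(\sigma))\le\sigma x_1\}$. Both functions are continuous on $[0,1]$. We need two facts.

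1) The hyperplane $H_1=\{x_1=0\}$ is a mirror of $K$. Hence *all the $H_\sigma$ are halving hyperplanes if and only if $V$ is constant.*

2) For $0<\sigma<1$,

$$V'(\sigma)=\frac1{\sigma\gamma}\int_{K\cap H_\sigma}\bigl(y-p(\sigma)+\sigma\gamma^2p'(\sigma)\bigr)\,dS . \tag{2}$$

To see (2), write $H_\sigma$ as the graph of $g(\sigma,x)=p(\sigma)+\sigma x_1/\gamma$. Compute $V$ by integrating over $x$ the length of the vertical chord of $K$ below this graph. The length is locally Lipschitz in $\sigma$, and $(x,g(\sigma,x))\in\partial K$ only for a null set of $x$. So $V'$ is the integral of $\partial_\sigma g$ over the projection of $K\cap H_\sigma$ to the $x$-space. On $H_\sigma$ we have $dx=\gamma\,dS$ and

$$\partial_\sigma g=p'(\sigma)+\frac{x_1}{\gamma^3}=p'(\sigma)+\frac{y-p(\sigma)}{\sigma\gamma^2},$$

which gives (2).

### 2.2. Integral equations

We describe the generating curve of $K$ by an unknown function $r$, analytic near $[-1,1]$:

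$$|x|=X(s)=\sqrt{1-s^2}\;r(s),\qquad y=Y(s)=p(s)+s\,r(s),\qquad -1\le s\le1. \tag{3}$$

With this choice, the chord cut by $H_\sigma$ from the meridian plane ends at the parameters $s=\pm\sigma$, whatever $r$ is. Define

$$w(s)=Y'(s),\qquad q(\sigma,s)=\frac{p(\sigma)-p(s)}{\sigma^2-s^2}, \tag{4}$$

$$\Psi(\sigma,s)=r(s)^2+(1-\sigma^2)\,q\,\bigl(2s\,r(s)-(\sigma^2-s^2)\,q\bigr), \tag{5}$$

$$\Phi(\sigma,s)=s\,r(s)-(\sigma^2-s^2)\,q+(1-\sigma^2)\,\sigma p'(\sigma). \tag{6}$$

Since $p$ is even, $q$ has no singularity at $s=\pm\sigma$.

We call the pair $(p,r)$ *admissible* if

- $r$, $w$ and $\Psi$ are positive for $|s|,|\sigma|\le1$, and
- the hypersurface (3) bounds a convex body $K$ with all the points $(0,p(\sigma))$ in its interior.

Let $(p,r)$ be admissible and $0<\sigma<1$. By (3) and (4),

$$Y(s)-p(\sigma)=s\,r(s)-(\sigma^2-s^2)\,q. \tag{7}$$

At the height $y=Y(s)$, the hyperplane $H_\sigma$ has $x_1=\gamma(Y(s)-p(\sigma))/\sigma$. The slice of $K\cap H_\sigma$ at this height is therefore a $(d-2)$-dimensional ball of squared radius

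$$Z=X(s)^2-\frac{1-\sigma^2}{\sigma^2}\bigl(Y(s)-p(\sigma)\bigr)^2=\frac{\sigma^2-s^2}{\sigma^2}\,\Psi(\sigma,s), \tag{8}$$

and it is empty if $Z<0$. The second equality follows from (7) and the identity $\sigma^2(1-s^2)-s^2(1-\sigma^2)=\sigma^2-s^2$.

Since $\Psi>0$, the slice is nonempty exactly for $|s|\le\sigma$. The distance between neighbouring slices within $H_\sigma$ is $dy/\sigma=w\,ds/\sigma$. Also, by (7), the integrand of (2) equals $\Phi$. Substitute $s=\sigma z$ and introduce the operator

$$(\mathcal TG)(\sigma)=\int_{-1}^1(1-z^2)^m\,G(\sigma,\sigma z)\,dz . \tag{9}$$

We obtain

$$A(\sigma)=\kappa_{d-2}\,\mathcal T[\Psi^m w](\sigma),\qquad V'(\sigma)=\frac{\kappa_{d-2}}{\sigma\gamma}\,\mathcal T[\Psi^m\Phi w](\sigma). \tag{10}$$

We have $\kappa_{d-2}\mathcal T[1]=\kappa_{d-1}$. So, for an admissible pair, the $H_\sigma$ are halving hyperplanes with sections of area $\kappa_{d-1}$ if and only if

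$$\mathcal T[\Psi^m w]=\mathcal T[1],\qquad \mathcal T[\Psi^m\Phi w]=0\qquad(0<\sigma<1). \tag{11}$$

The values $\sigma=0$ and $\sigma=1$ are covered by continuity.

### 2.3. Steps towards an equation in a Banach algebra

The operator $\mathcal T$ is smoothing, so the implicit function theorem cannot be applied to (11) as it stands. We remove the smoothing in spaces of power series with real coefficients. Fix $R>1$ and define

$$\mathcal A=\Bigl\{\sum_{j\ge0} f_js^j:\ \ \|f\|=\sum|f_j|R^j<\infty\Bigr\},$$

$$\mathcal B=\Bigl\{\sum_{i\ \mathrm{even}}\ \sum_{j\ge0} g_{ij}\sigma^is^j:\ \ \|G\|=\sum|g_{ij}|\,(1+i)^{d/2}R^{i+j}<\infty\Bigr\},$$

$$\mathcal P=\Bigl\{\sum_{i\ge2,\ i\ \mathrm{even}}p_i\sigma^i:\ \ \|p\|=\sum|p_i|\,(1+i)^{d/2+1}R^i<\infty\Bigr\}.$$

Since $1+i+i'\le(1+i)(1+i')$, the space $\mathcal B$ is a Banach algebra. It contains $\mathcal A$ as a closed subalgebra with the same norm. On the square $|\sigma|,|s|\le1$ we have $|G(\sigma,s)|\le\|G\|$.

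The extra weight in $\mathcal B$ falls on $\sigma$ only. This is essential, because the unknown enters (4)–(6) only as a function of $s$.

As the unknown we take

$$f=(s\,r)'\in\mathcal A,\qquad\text{so that}\qquad r=\sum_j\frac{f_j}{j+1}\,s^j,\qquad w=f+p'(s). \tag{12}$$

The linear map $f\mapsto r$ has norm 1. The linear maps sending $p\in\mathcal P$ to $q$, to $\sigma p'(\sigma)$ and to $p'(s)$ are bounded into $\mathcal B$ (Appendix A.1). Hence $\Psi$, $\Phi$ and $w$ are continuous polynomial maps from $\mathcal P\times\mathcal A$ to $\mathcal B$.

At $(p,f)=(0,1)$ we have $\Psi=1$. Near this point $\|\Psi-1\|<1$, so the binomial series defines $\Psi^m\in\mathcal B$ as an analytic function of $(p,f)$. On the square $|\sigma|,|s|\le 1$ it agrees with the ordinary power of the positive function $\Psi$.

### 2.4. The fractional derivative

If $h$ is an even function of $s$ alone, then

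$$\sigma^{d-1}(\mathcal Th)(\sigma)=\int_0^{\sigma^2}(\sigma^2-\tau)^{d/2-1}\,\tau^{-1/2}h(\sqrt\tau)\,d\tau .$$

Up to a constant factor, this is a Riemann–Liouville integral of order $d/2$. Its inverse is a derivative of the same order, and we only need the action of that inverse on monomials. For even $j$ let

$$\beta_j=\int_{-1}^1(1-z^2)^mz^j\,dz .$$

Then $\mathcal T[\sigma^is^j]=\beta_j\sigma^{i+j}$ for even $j$, and $\mathcal T[\sigma^is^j]=0$ for odd $j$. For even $i$ define

$$\mathcal S[\sigma^is^j]=\begin{cases}\dfrac{\beta_j}{\beta_{i+j}}\,s^{i+j}& j\text{ even},\\[2mm] 0& j\text{ odd}.\end{cases} \tag{13}$$

Appendix A.2 shows that

$$\beta_j/\beta_{i+j}\le(1+i)^{d/2}\qquad(i,j\text{ even}). \tag{14}$$

Hence $\mathcal S$ extends to a linear operator $\mathcal B\to\mathcal A$ with $\|\mathcal SG\|\le\|G\|$. It has the following properties.

- $\mathcal SG$ is an even series with constant term $G(0,0)$.
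- If $G$ does not depend on $\sigma$, then $\mathcal SG$ is the even part of $G$.
- $\mathcal TG=\mathcal T[\mathcal SG]$ on $[0,1]$. This holds for monomials by (13), and in general by absolute convergence.

Since $\Phi(0,0)=0$, the series $\mathcal S[\Psi^m\Phi w]$ has no constant term. Division by $s$ is a bounded operation on such series. Therefore

$$E(p,f)=\mathcal S[\Psi^mw]+s^{-1}\,\mathcal S[\Psi^m\Phi w] \tag{15}$$

is an analytic map from a neighbourhood of $(0,1)$ in $\mathcal P\times\mathcal A$ to $\mathcal A$.

The first term of (15) is even and the second is odd. So the single equation

$$E(p,f)=1 \tag{16}$$

says that $\mathcal S[\Psi^mw]=1$ and $\mathcal S[\Psi^m\Phi w]=0$. Applying $\mathcal T$ shows that (16) implies both equations (11).

## 3. Solutions

### 3.1. Existence and uniqueness

The unit ball corresponds to $p=0$ and $f=r=1$. Lemma 1 solves (16) near this point, and Lemma 2 shows that the solutions describe convex bodies. Together they give Theorem 1.

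*Lemma 1: there are $\varepsilon_1,\eta>0$ such that, for every $p\in\mathcal P$ with $\|p\|<\varepsilon_1$, equation (16) has exactly one solution $f=f_p$ with $\|f-1\|<\eta$. The map $p\mapsto f_p$ is analytic, and $f_p=1$ for $p=0$.*

*Proof of Lemma 1:* For $p=0$ we have $q=0$, $\Psi=r^2$, $\Phi=sr$ and $w=f$. None of these depends on $\sigma$, so

$$E(0,f)=\bigl[r^{d-2}f\bigr]_{\rm even}+\bigl[r^{d-1}f\bigr]_{\rm odd}.$$

In particular $E(0,1)=1$. By (12), a variation $s^j$ of $f$ produces the variation $s^j/(j+1)$ of $r$. Hence the derivative of $E$ with respect to $f$ at $(0,1)$ is the diagonal operator

$$s^j\longmapsto\begin{cases}\Bigl(1+\dfrac{d-2}{j+1}\Bigr)s^j& j\text{ even},\\[3mm]\Bigl(1+\dfrac{d-1}{j+1}\Bigr)s^j& j\text{ odd}.\end{cases} \tag{17}$$

Its multipliers lie between $1$ and $d$, so it is an isomorphism of $\mathcal A$. The statement now follows from the implicit function theorem for analytic maps between Banach spaces (Deimling, 1985, §15). •

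### 3.2. Convexity and asymmetry of the solutions

*Lemma 2: if $\|p\|$ and $\|f-1\|$ are sufficiently small, then $(p,r)$ is admissible. The corresponding body has real-analytic boundary and positive Gauss curvature.*

*Proof of Lemma 2:* Since $R>1$, the functions $p$ and $r$ are analytic near $[-1,1]$. The $C^2[-1,1]$ norms of $p$ and $r-1$ are bounded by constant multiples of $\|p\|$ and $\|f-1\|$, respectively. Thus $r$ and $w$ are uniformly close to 1, and so is $\Psi$ by Section 2.3.

The hypersurface (3), including its two points on the axis, is the image of the unit sphere under

$$F(v)=r(v_d)\,v+p(v_d)\,e_d,\qquad v\in S^{d-1}.$$

The map $F$ is real-analytic and $C^2$-close to the inclusion of the sphere. It is therefore an embedding whose second fundamental form is definite everywhere. By Hadamard's theorem, a compact connected hypersurface of dimension at least two with this property bounds a convex body (Kobayashi and Nomizu, 1969, Chapter VII, §5).

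This body is close to the unit ball. The points $(0,p(\sigma))$ are close to the origin, so they lie in its interior. •

*Theorem 1: let $d\ge3$ and $R>1$. There is an $\varepsilon_0>0$ such that every $p\in\mathcal P$ with $\|p\|<\varepsilon_0$ determines a convex body of revolution $K_p\subset\mathbb R^d$ with the following properties.*

*(i) The boundary of $K_p$ is real-analytic and has positive Gauss curvature.*

*(ii) The halving hyperplanes of $K_p$ are the rotated copies of the hyperplanes (1), and every halving section has area $\kappa_{d-1}$.*

*(iii) If $p\ne0$, then $K_p$ has no centre of symmetry. In particular, it satisfies (V) and (A) but is not a ball.*

*(iv) $K_p$ and $K_{\tilde p}$ are similar only if $\tilde p=\pm p$.*

*Proof of Theorem 1:* Choose $\varepsilon_0\le\varepsilon_1$ so small that Lemma 2 applies to $(p,f_p)$ whenever $\|p\|<\varepsilon_0$. Let $K_p$ be the resulting body. Then (i) holds. Equation (16) implies (11), which gives (ii).

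A centre of symmetry would lie on the axis and on every halving hyperplane. Then $p$ would be constant on $[0,1)$, hence zero. This proves (iii).

For (iv) we may assume, by (iii), that neither body is a ball. Such a body has only one axis of revolution. Indeed, suppose it had two axes, with independent directions $e$ and $e'$. Both pass through the centroid. The spherical gradient at $v$ of the radial function about the centroid is then parallel to the tangential parts of both $e$ and $e'$. These are independent for $v\notin\operatorname{span}(e,e')$, which is a dense subset of the sphere since $d\ge3$. So the radial function would be constant.

By (ii), a similarity from $K_p$ to $K_{\tilde p}$ is an isometry. It preserves the axis, on which it acts by $y\mapsto\pm y+c$. It also maps halving hyperplanes to halving hyperplanes of the same inclination. Therefore $\tilde p=\pm p+c$, and evaluation at $0$ gives $c=0$. •

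### 3.3. Examples

Every even polynomial vanishing at $0$ belongs to $\mathcal P$, so all its small multiples are allowed in Theorem 1. The simplest choice is $p=\varepsilon\sigma^2$. By Lemma 1, the solution is then a convergent power series in $\varepsilon$. Its first terms, computed in Appendix A.3, are

$$r(s)=1+\varepsilon\,(d\,s^3-2s)+O(\varepsilon^2). \tag{18}$$

In four dimensions the integrals can be eliminated. The reason is that $Z$ appears to the first power, so the profile drops out after one differentiation. This is also used by Haddad and Ryabogin (2026).

Let $d=4$, and put $b=(1-\sigma^2)p'(\sigma)$, $r_\pm=r(\pm\sigma)$ and $y=p(\sigma)+\sigma\zeta$. Equations (11) read

$$\int Z\,dy=\frac{4\sigma}3,\qquad \int Z\,\bigl(y-p(\sigma)+\sigma b\bigr)\,dy=0,$$

where $y$ runs from $Y(-\sigma)$ to $Y(\sigma)$, that is, $-r_-\le\zeta\le r_+$. The function $Z$ vanishes at both limits. By (8), its $\sigma$-derivative at fixed $y$ is $2\zeta(\zeta+b)/\sigma$. Differentiating the two equations gives

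$$\int_{-r_-}^{r_+}\zeta(\zeta+b)\,d\zeta=\frac23,\qquad \int_{-r_-}^{r_+}\zeta(\zeta+b)^2\,d\zeta=\frac23\bigl(p'-b-\sigma b'\bigr).$$

After subtracting $b$ times the first equation from the second, we obtain

$$\frac{r_+^3+r_-^3}{3}+b\,\frac{r_+^2-r_-^2}{2}=\frac23,\qquad
\frac{r_+^4-r_-^4}{4}+b\,\frac{r_+^3+r_-^3}{3}=\frac23\bigl(p'-2b-\sigma b'\bigr). \tag{19}$$

The Jacobian of (19) with respect to $(r_+,r_-)$ is nonsingular near $r_\pm=1$, $b=0$. So for a small polynomial $p$, the function $r$ is algebraic. Then $X^2$ and $Y$ are algebraic functions of $s$, and $\partial K_p$ lies in a real algebraic hypersurface of $\mathbb R^4$.

### 3.4. Constant area together with constant inertia

In the plane, conditions (A) and (I) are equivalent. For $d\ge3$, no non-spherical body of revolution satisfies both.

*Theorem 2: let $K\subset\mathbb R^d$, $d\ge3$, be a convex body of revolution, and let $t$ be a continuous function on $S^{d-1}$. Suppose that the sections of $K$ by the hyperplanes $\{u:u\cdot\xi=t(\xi)\}$ have constant positive area and constant polar moment of inertia about their centroids. Then $K$ is a ball.*

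*Proof of Theorem 2:* The section with $\xi=e_d$ is a $(d-1)$-dimensional ball, of radius $\rho$ say. Among convex sets of given volume, only balls minimize the polar moment of inertia. Hence every section of the family is a ball of radius $\rho$.

Let $\xi\ne\pm e_d$. After a rotation about the axis, $\xi=(-\sigma,0,\dots,0,\xi_d)$ with $\sigma>0$ and $\sigma^2+\xi_d^2=1$. Let $\bar X(y)$ be the radius of $K$ at height $y$, and let $y_c$ be the height of the centre of the section. Computing the squared radius of a horizontal slice of the section in two ways gives

$$\bar X(y)^2-\frac{(\xi_dy-t(\xi))^2}{\sigma^2}=\rho^2-\frac{(y-y_c)^2}{\sigma^2}\qquad\text{for }|y-y_c|<\rho\sigma .$$

So $\bar X(y)^2+y^2$ is an affine function of $y$ on this interval. The corresponding zone of $\partial K$ therefore lies on a sphere $\Sigma(\xi)$ centred on the axis. This sphere contains the relative boundary of the section.

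The cutting hyperplane meets the interior of $K$. Otherwise the section would be a flat face of positive area, and its rotated copies would be uncountably many distinct such faces. The sections thus vary continuously with $\xi$, and the zones belonging to nearby directions overlap. Hence $\Sigma(\xi)$ is locally constant on the connected set $S^{d-1}\setminus\{\pm e_d\}$. It is therefore one sphere $\Sigma$.

All the sections have radius $\rho$, so all these hyperplanes are at the same distance from the centre of $\Sigma$. By continuity, the signed distance is constant as well. Every point of $\Sigma$ lies on such a hyperplane for some $\xi\ne\pm e_d$. Thus $\Sigma\subset\partial K$, and $K$ is a ball. •

In particular, the halving sections of $K_p$ do not satisfy (I) when $p\ne0$. Among bodies of revolution, the ball is the only solution that the present problem shares with Ulam's problem for density ½.

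## 4. Discussion

Theorem 1 answers the question of Croft, Falconer and Guy for the pair (V), (A) in the negative in every dimension $d\ge3$. The examples can be chosen analytic, positively curved and arbitrarily close to a ball, so no regularity or closeness assumption restores uniqueness.

The area of the halving sections can also be prescribed. Let $\alpha\in\mathcal B$ be small and depend on $\sigma$ only. Replacing the right side of (16) by $1+\mathcal S\alpha$, the same proof gives a body with halving hyperplanes (1) and with $A(\sigma)=\kappa_{d-1}(1+\alpha(\sigma))$.

Our construction is limited to the volume fraction ½. For this fraction the hyperplanes with normals $\xi$ and $-\xi$ coincide, which leaves the function $p$ free. For other fractions there are two hyperplanes orthogonal to each direction, and this paper does not decide whether non-spherical solutions exist. Likewise, Theorem 2 settles the pair (A), (I) only for bodies of revolution.

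## A Appendix

This appendix contains the estimates used in Section 2 and the calculation of (18).

### A.1 The terms depending on $p$

For even $i\ge2$,

$$\frac{\sigma^i-s^i}{\sigma^2-s^2}=\sigma^{i-2}+\sigma^{i-4}s^2+\dots+s^{i-2}.$$

There are $i/2$ terms, each of norm at most $(1+i)^{d/2}R^{i}$ in $\mathcal B$. Hence $\|q\|\le\|p\|$.

The monomial $\sigma^i$ of $p$ contributes $i\sigma^i$ to $\sigma p'(\sigma)$ and $is^{i-1}$ to $p'(s)$. Both have norm at most $(1+i)^{d/2+1}R^i$ in $\mathcal B$. So $\|\sigma p'(\sigma)\|\le\|p\|$ and $\|p'(s)\|\le\|p\|$.

### A.2 Proof of inequality (14)

In terms of Euler's beta function, $\beta_j=B\bigl(\tfrac{j+1}2,\tfrac d2\bigr)$. Therefore

$$\frac{\beta_j}{\beta_{j+2}}=1+\frac d{j+1}. \tag{20}$$

Since $d/2\ge1$, Bernoulli's inequality gives $1+\frac{d}{2l+1}\le\bigl(\frac{2l+3}{2l+1}\bigr)^{d/2}$. Consequently

$$\frac{\beta_j}{\beta_{i+j}}=\prod_{l=0}^{i/2-1}\Bigl(1+\frac d{j+2l+1}\Bigr)\le\prod_{l=0}^{i/2-1}\Bigl(\frac{2l+3}{2l+1}\Bigr)^{d/2}=(1+i)^{d/2}.$$

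### A.3 The first-order term

Let $p=\varepsilon\sigma^2$, so that $q=\varepsilon$. Write $r=1+\varepsilon c(s)+O(\varepsilon^2)$ with $c=\sum c_js^j$.

The coefficient of $\varepsilon$ in $\Psi^mw$ is

$$(d-2)c+(sc)'+(d-2)(1-\sigma^2)s+2s .$$

The last two terms are odd in $s$, so $\mathcal S$ annihilates them. The even part of (16) therefore gives $c_j=0$ for even $j$.

The coefficient of $\varepsilon$ in $\Psi^m\Phi w$ is

$$s\bigl((d-1)c+(sc)'\bigr)+(d+1)s^2+\sigma^2-(d-2)\sigma^2s^2-2\sigma^4 .$$

By (13) and (20),

$$\mathcal S[\sigma^2]=(d+1)s^2,\qquad \mathcal S[\sigma^2s^2]=\frac{d+3}{3}\,s^4,\qquad \mathcal S[\sigma^4]=\frac{(d+1)(d+3)}{3}\,s^4 .$$

The odd part of (16) thus becomes

$$\sum_{j\text{ odd}}(j+d)\,c_js^j+2(d+1)\,s-d(d+3)\,s^3=0 .$$

Hence $c=d\,s^3-2s$. For $d=4$, linearizing (19) gives the same result.
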